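\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\Cy}{\mathcal{C}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\ez}{\mathbf{e}_3}
\newcommand{\la}{\lambda}
\newcommand{\eop}{\ \ $\blacksquare$\medskip}

\begin{document}

\title{Universal Bursting Dynamics of the 3D Euler Equations in Every Cylinder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study smooth perturbations of a fast rigid rotation for the 3D incompressible Euler equations in a circular cylinder. Golse, Mahalov and Nicolaenko found bursts of enstrophy for special ratios of height to radius, under the hypothesis of a single resonant triad. We remove both restrictions. In every cylinder, a homogeneous quadratic system of ordinary differential equations is shadowed by smooth Euler flows if and only if it conserves energy and helicity. The shadowing holds in any Sobolev norm, on arbitrarily long time intervals, and with prescribed ratios between the length scales of the variables. In particular the enstrophy can approximate any positive continuous function of time. We also construct flows which send almost all the energy of the perturbation to scales $\rho$ times smaller, and take it back, in a number of turnover times bounded independently of $\rho$. This order is optimal. Our flows oscillate on scales that are small compared with the cylinder.
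\end{abstract}

%-------------------------------------------------
\section{Introduction}
%-------------------------------------------------

Much is now known about the growth of vorticity in smooth 3D Euler flows. Supercritical Sobolev norms can inflate instantly \cite{J-MZ-O}. Singularities form from $C^{1,\alpha}$ data \cite{El} and from smooth data in a cylinder \cite{Ch-Hou}, and recent preprints obtain them from smooth data without boundary \cite{OAI}, \cite{A-B-C}. These results concern the size of derivatives. The present article asks how the bulk of the \textit{energy} can move between scales while the flow stays smooth, and how fast.

The Euler equations in Lam\'e form are
\begin{equation}\label{euler}
\partial_t V+\curl V\times V+\nabla p=0,\qquad \nabla\cdot V=0,\qquad V\cdot\mathbf n=0\ \text{ on the boundary}.
\end{equation}
They have two quadratic invariants: the energy and, when the vorticity is tangent to the boundary, the helicity. Their classical finite-dimensional models are the systems of hydrodynamic type of Gledzer, Dolzhansky and Obukhov \cite{G-D-O}:
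\begin{equation}\label{hydro}
\dot y=B(y),\quad y\in\bR^n,\qquad \sum_i y_iB_i(y)\equiv0,\qquad \sum_i\zeta_iy_iB_i(y)\equiv0,
\end{equation}
where $B$ is a homogeneous quadratic map. The simplest example is the rigid body. Truncated inviscid shell models are further examples.

Golse, Mahalov and Nicolaenko \cite{G-M-N} considered perturbations of a fast rotation in a cylinder of height $h$ and radius $R$, building on \cite{B-M-N} and \cite{M-N-B-G}. For a countable set of ratios $h/R$, three vorticity waves are in resonance. If there is only one such triad up to symmetries (their Hypothesis 3.3), the limit equations are those of a rigid body. Their Theorems 3.9 and 3.11 then give orbits along which the enstrophy and the squared $H^3$ norm grow by factors of order $\rho^2$ and $\rho^6$. Here $\rho$ is the ratio of the wave numbers in the triad, and the cylinder is chosen according to $\rho$. The duration of the burst contains a factor $\ln\rho$. The same article singles out the general question behind this example: are solutions of systems such as (\ref{hydro}) close to Euler flows in strong norms, on arbitrarily long time intervals?

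We answer this question for all systems (\ref{hydro}), and we find the optimal order of the bursting time. The following statements hold for exact smooth solutions of (\ref{euler}), for \textit{every} $h/R$, and with no hypothesis on resonances. Energy and norms always refer to the perturbation of the rotation.
\begin{itemize}
\item Every system (\ref{hydro}) is shadowed by Euler flows in $H^S$, for any $S$. Each variable $y_i$ may be placed at any relative wave number $\kappa_i\ge|\zeta_i|$, $\kappa_i>0$. The two conservation laws are also necessary (Theorem \ref{universal} and Remark \ref{converse}).
\item The distribution of the energy among finitely many scales can follow any continuous path, up to an arbitrarily small error. Hence bursts of every shape occur (Corollary \ref{shape}).
\item The squared $H^s$ norms can burst by the factors $(1+O(\epsilon))\rho^{2s}$, simultaneously for $0\le s\le S$, in a number of turnover times that does not depend on $\rho$ (Theorem \ref{burst}). This number cannot tend to zero (Proposition \ref{lower}).
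\end{itemize}

The price of treating every cylinder is that the basic wave number $\mu$ is large, and that the rotation $\Omega$ is a large multiple of $\mu$, the multiple being chosen first. We make no claim about the limit $\Omega\to\infty$ with fixed data. In that limit a generic cylinder has no strict three-wave resonance \cite{M-N-B-G}.

The closest earlier result on (\ref{hydro}) is due to Tao \cite{Ta2}; see also \cite{To}. He embeds every energy-conserving quadratic system exactly in the Euler equations of a Riemannian manifold, whose dimension and metric depend on the system. Our embedding is approximate, but it takes place in a fixed flat three-dimensional domain and controls the length scales. Our fast burst follows an Obukhov chain with superexponentially growing scales. Palasek \cite{Pa} proved blowup for such chains by integrating backward in time, and raised the problem of embedding them in the fluid equations. We use the same kind of scales and also integrate backward, from a state in which the last shell holds all the energy. The construction of a resonant set by generations is in the spirit of \cite{C-K-S-T-T}.

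Section 2 shows that finite resonant families of plane waves are shadowed in any cylinder. Section 3 builds a binary tree of resonant triads which carries the fast burst. Section 4 treats general systems. There we take many independent triads and lock their amplitudes together by a weak steady vertical flow. The Appendix verifies that this creates no unwanted resonance.

%-------------------------------------------------
\section{Vorticity waves and shadowing of resonant orbits}
%-------------------------------------------------

Let $\Cy=\{x_1^2+x_2^2<R^2\}\times\bR/h\mathbf Z$, with $h,R>0$ arbitrary. Write $Jx=\ez\times x$. The field
\[
V(t,x)=\tfrac\Omega2\,\ez\times x+e^{\Omega Jt/2}u(t,e^{-\Omega Jt/2}x)
\]
solves (\ref{euler}) in $\Cy$ if and only if, with a modified pressure,
\begin{equation}\label{EC}
\partial_tu+u\cdot\nabla u+\Omega\,\ez\times u+\nabla p=0,\qquad\nabla\cdot u=0,\qquad u\cdot\mathbf n|_{\partial\Cy}=0 .
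\end{equation}
We work with (\ref{EC}). We denote by $u^L$ the solution, with the same initial data, of the linear equation obtained by deleting $u\cdot\nabla u$.

Fix any nonempty open set $D\subset\{x_1^2+x_2^2<R^2,\ 0<x_3<h\}$. Our initial data will lie in $C_c^\infty(D)$, so that $u$ conserves energy and helicity \cite{M-N-B-G}. Set
\[
\langle f,g\rangle=\frac1{2|D|}\int_\Cy f\cdot g,\qquad \|f\|^2=\langle f,f\rangle,\qquad
\|f\|_{S,\mu}=\sum_{s=0}^S\mu^{-s}\|\nabla^sf\|,
\]
and $\Xi_s(t)=\|\curl^su(t)\|^2$. Thus $\Xi_0$ is the energy and $\Xi_1$ the enstrophy. Throughout, $s$ and $S\ge1$ are integers.

\begin{defn}
A statement holds \emph{in the fast rotation regime} if there is $\omega_0$, and for each $\omega\ge\omega_0$ there is $\mu_0(\omega)$, such that it holds whenever $\mu\ge\mu_0(\omega)$ and $\Omega=\omega\mu$. The thresholds may depend on all the other data of the statement.
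\end{defn}

A \textit{wave} is a triple $(k,\la,\Phi)$, where $k\in\bR^3\setminus\{0\}$, $\la=\pm|k|$, and $\Phi$ is a complex unit vector with $ik\times\Phi=\la\Phi$. Its \textit{frequency} is $\sigma=k\cdot\ez/\la$. Its \textit{conjugate} is $(-k,\la,\bar\Phi)$, of frequency $-\sigma$. If $P$ is the Leray projector, then
\[
P(\ez\times\Phi e^{ik\cdot x})=-i\sigma\Phi e^{ik\cdot x}.
\]
A solenoidal trigonometric polynomial in $(\tau,x)$ with zero spatial mean is a sum of terms $b\,\Phi e^{i(k\cdot x+\nu\tau)}$. Such a term is \textit{resonant} if $\nu=\sigma$. Let $\mathcal R$ be the operator which keeps the resonant terms.

\begin{defn}
A \emph{resonant orbit} is a finite sum
\[
U(t,\tau,x)=\sum_j a_j(t)\Phi_je^{i(k_j\cdot x+\sigma_j\tau)}+c.c.
\]
which solves the untruncated resonant Euler equation $\partial_tU=\mathcal RP(U\times\curl U)$.
\end{defn}

A pair of waves contributes to $U\times\curl U$ the term
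\begin{equation}\label{pair}
(\la_2-\la_1)\,a_1a_2\,\Phi_1\times\Phi_2\;e^{i((k_1+k_2)\cdot x+(\sigma_1+\sigma_2)\tau)}.
\end{equation}
This term vanishes if $\la_1=\la_2$. Its projection has no resonant part if
\begin{equation}\label{NR}
(\sigma_1+\sigma_2)^2|k_1+k_2|^2\ne\big((k_1+k_2)\cdot\ez\big)^2 .
\end{equation}
In either case we call the pair \textit{inactive}.

A \textit{triad} consists of three waves $0,1,2$ of positive frequencies with $k_0=k_1+k_2$ and $\sigma_0=\sigma_1+\sigma_2$. The \textit{pairs of the triad} are $(1,2)$, $(0,\bar2)$, $(0,\bar1)$ and their conjugates. The next computation is classical \cite{Wa}.

\begin{lem}\label{triadlem}
After a change of the phase of $\Phi_1$, the pairs of a triad contribute to the resonant equation the terms
\begin{equation}\label{triad}
\dot a_0=-\sigma_0\gamma\,a_1a_2,\qquad \dot a_1=\sigma_1\gamma\,a_0\bar a_2,\qquad\dot a_2=\sigma_2\gamma\,a_0\bar a_1 .
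\end{equation}
If $\mathcal A$ is the area of the triangle with sides $|\la_0|,|\la_1|,|\la_2|$, then
\begin{equation}\label{gamma}
\sigma_0\gamma=\frac{\mathcal A\,|\la_1-\la_2|\,|\la_0+\la_1+\la_2|}{\sqrt2\,|\la_0\la_1\la_2|}.
\end{equation}
\end{lem}

\textit{Proof.} Let $\Delta=\det(\bar\Phi_0,\Phi_1,\Phi_2)$. By (\ref{pair}), the three coefficients are $(\la_2-\la_1)\Delta$, $(\la_0-\la_2)\bar\Delta$ and $(\la_1-\la_0)\bar\Delta$. The vertical component of $k_0=k_1+k_2$ reads $\la_0\sigma_0=\la_1\sigma_1+\la_2\sigma_2$. Hence
\[
\frac{\la_1-\la_2}{\sigma_0}=\frac{\la_0-\la_2}{\sigma_1}=\frac{\la_1-\la_0}{\sigma_2}.
\]
This gives (\ref{triad}) with $\gamma=(\la_1-\la_2)\Delta/\sigma_0$, once the phase is chosen to make $\gamma\ge0$. Let $e$ be a unit normal to the triangle. Up to phases, $\sqrt2\,\Phi_j=e+ik_j\times e/\la_j$. Expanding the determinant gives $|\Delta|=2^{-3/2}\,2\mathcal A\,|\sum_{i<j}(\la_i\la_j)^{-1}|$, which is (\ref{gamma}).\eop

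For real trigonometric polynomials on $\bR^3$, let $[F,G]$ be half the mean value of $F\cdot G$, and let $[F]=[F,F]^{1/2}$. If the vectors $\pm k_j$ are distinct, then $[\curl^sU]^2=\sum\la_j^{2s}|a_j|^2$.

\begin{thm}\label{shadow} (Shadowing.)
Consider a family of resonant orbits on $0\le t\le T$, built on one finite set of waves, with uniformly bounded coefficients. Let $S\ge1$ and $\epsilon>0$. In the fast rotation regime there is a linear map
\[
\mathcal T(be^{ik\cdot x})=\chi(x)\,be^{i\mu k'\cdot x},\qquad\chi\in C_c^\infty(D),\quad|k'-k|\le\omega^{-2},
\]
with the following properties.
\begin{itemize}
\item[(i)] For each orbit $U$ of the family, (\ref{EC}) has a smooth solution on $[0,T/\mu]$ with
\[
\|u(t)-\mathcal TU(\mu t,\Omega t,\cdot)\|_{S,\mu}\le\epsilon .
\]
The datum $u(0)\in C_c^\infty(D)$ depends linearly on $U(0,0,\cdot)$.
\item[(ii)] On the same interval, $\|\nabla u^L\|_{L^\infty}\le\mu\big(\epsilon+2\sum_j|k_j||a_j(0)|\big)$.
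\item[(iii)] If $F,G$ are real combinations of the given waves and their conjugates, then $\|\mathcal TF\|_{S,\mu}\le2\sum_{s\le S}[\curl^sF]$, and for $r,s\le S$
\[
\big|\mu^{-r-s}\langle\curl^r\mathcal TF,\curl^s\mathcal TG\rangle-[\curl^rF,\curl^sG]\big|\le\epsilon[F][G].
\]
\end{itemize}
\end{thm}

\textit{Proof.} All constants are uniform over the family. Only those written $C_\omega$ may depend on $\omega$, and none depends on $\mu$.

\textit{Step 1: averaging.} We use the standard corrector \cite{Sc}. Divide each nonresonant term $b\,\Phi e^{i(k\cdot x+\nu\tau)}$ of $P(U\times\curl U)$ by $i(\nu-\sigma)$, and call the finite sum so obtained $U^1$. Introduce a parameter $c=\sin^2\theta_0$. Then
\[
U^a=c\,U(ct,\omega t,x)+\omega^{-1}c^2\,U^1(ct,\omega t,x)
\]
solves
\begin{equation}\label{scaled}
\partial_tU^a+P(U^a\cdot\nabla U^a+\omega\,\ez\times U^a)=O(1/\omega).
\end{equation}
The error has a fixed finite spatial spectrum. The bound holds for its coefficients and for each of their $\theta_0$-derivatives.

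\textit{Step 2: exact periodic solutions.} The wave vectors generate a free abelian subgroup of $\bR^3$. Let $\xi_1,\dots,\xi_d$ be a basis of it. For $k=\sum n_l\xi_l$, replace $e^{ik\cdot x}$ by $e^{i\sum n_l\theta_l}$, as is usual for quasiperiodic fields (see e.g.\ \cite{Su-To}). Then $U^a$ becomes a function of $t$ and $(\theta_0,\dots,\theta_d)\in\mathbf T^{d+1}$.

Choose $\xi_l'\in\mathbf Q^3$ with $|\xi'_l-\xi_l|\le1$, and put $k'=\sum n_l\xi'_l$. We take $\xi_l'$ so close to $\xi_l$ that $|k'-k|\le\omega^{-2}$ on the spectra of $U^a$ and $U^a\otimes U^a$. Let $\nabla'=\sum_{l\ge1}\xi_l'\partial_{\theta_l}$. Let $P'$ be the Fourier multiplier which projects on $k'^\perp$ if $k'\ne0$, and vanishes if $k'=0$. On $\mathbf T^{d+1}$ we solve
\begin{equation}\label{lift}
\partial_t\mathcal U+P'(\mathcal U\cdot\nabla'\mathcal U+\omega\,\ez\times\mathcal U)=0,\qquad\mathcal U(0)=c\,P'U(0,0,\cdot).
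\end{equation}
Replacing $P,\nabla$ by $P',\nabla'$ in (\ref{scaled}) costs $O(\omega\cdot\omega^{-2})$. So $P'U^a$ satisfies both the equation and the initial condition in (\ref{lift}) up to $O(1/\omega)$, in every $H^m(\mathbf T^{d+1})$.

The operator $P'$ is an orthogonal projector which commutes with derivatives, and the Coriolis term is skew. For $m>S+1+(d+1)/2$, the usual commutator estimate therefore shows that $Y=\|\mathcal U-P'U^a\|_{H^m}$ obeys
\[
\dot Y\le C(Y+Y^2+1/\omega),\qquad Y(0)\le C/\omega .
\]
The same holds for the Galerkin approximations of (\ref{lift}). Higher norms obey linear Gronwall inequalities once the Lipschitz norm is bounded. Hence, for large $\omega$, (\ref{lift}) has a smooth solution on $[0,T]$, and
\begin{equation}\label{close}
\|\mathcal U-c\,U(ct,\omega t,\cdot)\|_{C^S(\mathbf T^{d+1})}\le C/\omega .
\end{equation}

Now substitute $\theta_l=\xi'_l\cdot x$ for $l\ge1$. We obtain a smooth field $\mathcal U(t,\theta_0,x)$, periodic in $x$ with zero mean. For each $\theta_0$ it solves (\ref{EC}) in $\bR^3$ with rotation $\omega$. Let $A$ and $p$ be its periodic vector potential and pressure, $A=\curl(-\Delta)^{-1}\mathcal U$, with $p$ of zero mean. All three are smooth in $(t,\theta_0,x)$ and vanish at $\theta_0=0$.

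\textit{Step 3: localization.} Choose $\vartheta\in C_c^\infty(D)$, independent of $\omega$ and $\mu$, equal to $\pi/2$ outside a subset of $D$ of small measure. Put $\chi=\sin^2\vartheta$. On the dilated cylinder $\mu\Cy$ define
\[
u^a=\curl\big(A(t,\vartheta(x/\mu),x)\big),\qquad p^a=p(t,\vartheta(x/\mu),x).
\]
A derivative which falls on $\vartheta(x/\mu)$ gains a factor $1/\mu$. Hence $u^a$ differs from $\mathcal U(t,\vartheta(x/\mu),x)$ by at most $C_\omega/\mu$ in $C^m$, where now $m=S+3$. It solves (\ref{EC}) with rotation $\omega$, up to a force $f$ with $\|f\|_{C^m}\le C_\omega/\mu$. The volume of $\mu\Cy$ is $C\mu^3$, so
\[
\|f\|_{W^{m,4}(\mu\Cy)}\le C_\omega\,\mu^{-1/4}.
\]

\textit{Step 4: stability.} We use three classical facts on $\Cy$ \cite{Bou-Br}, \cite{Eb-Ma}, \cite{Fu-Mo}. Smooth data have a unique smooth solution, which persists while its $H^3$ norm is bounded. The Leray projector is bounded on $L^4$. Solenoidal fields tangent to the boundary satisfy, for each $j\ge1$,
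\[
\|w\|_{W^{j,4}}\le C\big(\|w\|_{L^4}+\|\curl w\|_{W^{j-1,4}}\big).
\]
By scaling, the last two facts hold on $\mu\Cy$ uniformly in $\mu\ge1$. So does the embedding $W^{1,4}\subset L^\infty$, by the cone condition.

Let $\tilde u$ be the exact solution on $\mu\Cy$ with rotation $\omega$ and datum $u^a(0)$. Put $w=\tilde u-u^a$ and $q=\curl w$. Then
\begin{align*}
\partial_tw&=-P(\tilde u\cdot\nabla w+w\cdot\nabla u^a+\omega\,\ez\times w+f),\\
\partial_tq+\tilde u\cdot\nabla q&=q\cdot\nabla\tilde u+\curl u^a\cdot\nabla w-w\cdot\nabla\curl u^a+\omega\,\partial_3w-\curl f .
\end{align*}
Estimate the first equation in $L^4$ and the second in $W^{m-1,4}$. There is no boundary term, since $\tilde u$ is tangent. Thus $X=\|w\|_{L^4}+\|q\|_{W^{m-1,4}}$ obeys
\[
\dot X\le C_\omega(X+X^2+\mu^{-1/4}),\qquad X(0)=0 .
\]
For $\mu\ge\mu_0(\omega)$, the solution $\tilde u$ therefore exists on $[0,T]$, and $\|w\|_{C^S}\le C_\omega\mu^{-1/4}$.

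The field $u(t,x)=\tilde u(\mu t,\mu x)$ solves (\ref{EC}) with $\Omega=\omega\mu$. For $s\le S$, (\ref{close}) shows that $\mu^{-s}\nabla^s(u-\mathcal TU)$ is at most $C/\omega+C_\omega\mu^{-1/4}$ where $\chi\in\{0,1\}$. On the remaining set, whose measure is as small as we like, it is bounded for large $\mu$ by a constant independent of $\vartheta$. This proves (i).

For (ii), delete the quadratic term in (\ref{lift}). The modulus of each Fourier coefficient is then conserved, and Steps 3 and 4 apply to the linear equation. Finally, (iii) follows from the Riemann--Lebesgue lemma, because $|D|^{-1}\int\chi^2$ is close to $1$ and $k'$ is close to $k$.\eop

\begin{rem}
The theorem also holds in a cylinder closed by two flat lids. Reflect $u^a$ across $x_3=0$ and apply Step 4 with period $2h$. By uniqueness the solution keeps the symmetry, so it is tangent to the lids. Also, the scaling $u\mapsto\alpha u(\alpha t,x)$ replaces $\Omega$ by $\alpha\Omega$. Our solutions can thus be viewed as perturbations of a fixed rotation which stay of size $O(1/\omega)$ in $C^1$.
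\end{rem}

%-------------------------------------------------
\section{Strictly resonant Euler systems: complete bursts in bounded time}
%-------------------------------------------------

\begin{thm}\label{burst} (Complete bursts.)
Let $S\ge1$ and $0<\epsilon<1$. There are $T\le C_S\ln(2/\epsilon)$ and $\rho_0$, depending only on $S$ and $\epsilon$, with the following property. Take any cylinder, any $D$ and any $\rho\ge\rho_0$, and let $t^*=T/\mu$. In the fast rotation regime, (\ref{EC}) has a smooth solution on $[0,2t^*]$, with $u(0)\in C_c^\infty(D)$, such that for $0\le s\le S$
\[
\Big|\frac{\Xi_s(0)}{\mu^{2s}}-1\Big|\le\epsilon,\qquad
\Big|\frac{\Xi_s(t^*)}{(\rho\mu)^{2s}}-1\Big|\le\epsilon,\qquad
\Big|\frac{\Xi_s(2t^*)}{\mu^{2s}}-1\Big|\le\epsilon .
\]
Moreover $\|\nabla u^L(t)\|_{L^\infty}\le3\mu$ on $[0,2t^*]$. In particular $\|\nabla u(0)\|_{L^\infty}\le3\mu$.
\end{thm}

We measure time by the number of turnovers of the freely propagating initial waves,
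\[
\Theta(t)=\int_0^t\|\nabla u^L\|_{L^\infty}\,dt' .
\]
In Theorem \ref{burst}, $\Theta(t^*)\le3T$ for every $\rho$. No solution can do better than a bounded number.

\begin{prop}\label{lower}
Every smooth solution of (\ref{EC}), for any $\Omega$, satisfies
\[
\|u(t)-u^L(t)\|^2\le2\,\Theta(t)\,\|u(0)\|^2 .
\]
\end{prop}

\textit{Proof.} Both $u$ and $u^L$ have norm $\|u(0)\|$. The Coriolis terms cancel in
$\frac d{dt}\langle u,u^L\rangle=\langle u\cdot\nabla u^L,u\rangle\ge-\|\nabla u^L\|_{L^\infty}\|u(0)\|^2$.\eop

The linear flow exchanges no energy between the curl eigenmodes of the cylinder \cite{G-M-N}. So a transfer of a fixed fraction of the energy requires $\Theta$ to be bounded below.

\begin{rem}
The time in Theorems 3.9 and 3.11 of {\em\cite{G-M-N}} has been rescaled by the coupling coefficient of the triad. In physical time, (\ref{gamma}) gives $\sigma_0\gamma\le\sqrt2|\la_0|$ whenever $\la_1\la_2<0$. A single triad of this kind, whose small scales start with relative amplitude $1/\rho$, therefore needs at least of order $\ln\rho$ turnovers. Theorem \ref{burst} removes this logarithm. In the normalization of {\em\cite{G-M-N}} it gives
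\[
t^*\le2T\,|D|^{1/2}\,\mu^{s-1}\Big(\int_\Cy|\curl^su(0)|^2\Big)^{-1/2}.
\]
The factor $2T|D|^{1/2}$ replaces their $\rho^{-1}\ln\rho$, and it is as small as we like if $D$ is small.
\end{rem}

We turn to the proof of Theorem \ref{burst}. Let $M$ be large and $\rho\ge M$. Choose $J\ge1$ so that the scales
\[
N_0=1,\qquad N_j=\rho^{\,2^{j-J}}\quad(1\le j\le J)
\]
satisfy $M\le N_1<M^2$. Thus $N_{j+1}=N_j^2$ for $j\ge1$, and $N_J=\rho$. Put
\[
g_j=\tfrac14\,2^{-j/2}N_j .
\]
We index waves by the vertices $v$ of the binary tree of depth $J$. The root is $o$, the generation of $v$ is $|v|$, and its children are $v+$ and $v-$.

\begin{lem}\label{tree}
Let $M$ exceed an absolute constant. For every $\eta>0$ there are waves $(k_v,\la_v,\Phi_v)$, with distinct positive frequencies and $\la_o=1$, such that:
\begin{itemize}
\item[(a)] for $|v|<J$, $(v,v+,v-)$ is a triad, and every pair of waves or conjugates which is not a pair of one of these triads is inactive;
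\item[(b)] $\big||\la_v|-N_{|v|}\big|\le N_{|v|}/M$;
\item[(c)] if $\gamma_v$ is the coefficient of the triad at $v$ and $\pi_v=\sigma_v/\sigma_o$, then
$G_v:=\sigma_v\gamma_v(\pi_{v+}\pi_{v-}/\pi_v)^{1/2}$ satisfies $|G_v-g_{|v|}|\le\eta$.
\end{itemize}
\end{lem}

\textit{Proof.} Take $\sigma_o=1/10$, and add the children of one vertex at a time. Suppose that $v$ has generation $j$ and data $k,\la,\sigma$, where $\sigma\le1/10$. For $L>10|\la|$ and $|b|<1/2$ put
\[
\la_\pm=\pm L+\frac{b\la}2,\qquad p_\pm=\frac12\pm\frac{(2-b)\la}{4L},\qquad\sigma_\pm=p_\pm\sigma .
\]
Then $\sigma_++\sigma_-=\sigma$ and $\la_+\sigma_++\la_-\sigma_-=\la\sigma$. So the vertical components $\la_\pm\sigma_\pm$ add up to that of $k$. The horizontal components must have lengths $r_\pm=|\la_\pm|(1-\sigma_\pm^2)^{1/2}$, and
\[
|r_+-r_-|\le|\la|\,(\tfrac12+\sigma^2)<|\la|(1-\sigma^2)^{1/2}<r_++r_- .
\]
Hence they form a triangle with the horizontal component of $k$. Fixing its orientation, we obtain a triad $k=k_++k_-$ which depends real-analytically on $(L,b)$.

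We require that $\sigma_+$ and $\sigma_-$ differ from each other and from all earlier frequencies. We also require (\ref{NR}) for the pair $(+,\bar-)$, and for each child paired with an earlier wave or conjugate other than $\bar v$. Each requirement says that an analytic function of $(L,b)$ does not vanish. We check that none of these functions vanishes identically.

This is clear for the frequencies. For (\ref{NR}), let $L\to\infty$. Then $\sigma_\pm\to\sigma/2$, and for any fixed vector $q$
\[
\frac{|(k_\pm+q)\cdot\ez|}{|k_\pm+q|}\longrightarrow\frac\sigma2 .
\]
An earlier wave or conjugate other than $\bar v$ has a frequency $\sigma'\notin\{0,-\sigma\}$. So $|\sigma/2+\sigma'|\ne\sigma/2$, and (\ref{NR}) holds for large $L$. For the pair $(+,\bar-)$, the wave vector is $2k_+-k$ and the frequency tends to $0$, so (\ref{NR}) holds again. The admissible $(L,b)$ are therefore dense. This gives (a).

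By Heron's formula, $\mathcal A=\frac12|\la|(1-b^2)^{1/2}(L^2-\la^2/4)^{1/2}$. Then (\ref{gamma}) yields
\[
\sigma\gamma_v=\frac{|\la|}{\sqrt2}\,(1+b)\sqrt{1-b^2}\;\big(1+O(\la^2/L^2)\big).
\]
We always take $L$ very close to $N_{j+1}$, which gives (b). Also $2p_\pm=1+O(N_j/N_{j+1})$ and $\sum N_j/N_{j+1}=O(1/M)$. Hence $\pi_v=2^{-j}(1+O(1/M))$, and
\[
G_v=2^{-j/2}N_j\,\frac{(1+b)\sqrt{1-b^2}}{2\sqrt2}\,\big(1+O(1/M)\big),
\]
with absolute constants. The fraction is less than $0.2$ at $b=-0.4$ and greater than $0.35$ at $b=0$. So $G_v=g_j$ for $L=N_{j+1}$ and some $b\in(-0.4,0)$. An admissible $(L,b)$ close enough to this point gives (c).\eop

Normalize the phases from the root to the leaves as in Lemma \ref{triadlem}, and put $a_v=\sqrt{\pi_v}\,y_v$ with $y_v$ real. Let $v^*$ be the parent of $v$ and $v'$ its sibling. By (a), every solution of
\begin{equation}\label{treeode}
\dot y_v=G_{v^*}\,y_{v^*}y_{v'}-G_v\,y_{v+}y_{v-}
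\end{equation}
is a resonant orbit. Terms with a missing vertex are omitted. If $G_v=g_{|v|}$, the ansatz $y_v=y_{|v|}$ reduces (\ref{treeode}) to the Obukhov chain
\begin{equation}\label{obukhov}
\dot y_j=g_{j-1}y_{j-1}y_j-g_jy_{j+1}^2,\qquad0\le j\le J,\qquad y_{-1}=y_{J+1}=0 .
\end{equation}
Since $\sum_{|v|=j}\pi_v=1$, the energy of generation $j$ is $y_j^2$. We solve (\ref{obukhov}) backward from the top of the burst.

\begin{lem}\label{back}
Let $\dot x_j=g_jx_{j+1}^2-g_{j-1}x_{j-1}x_j$, with $x(0)=(0,\dots,0,1)$. If $M$ exceeds an absolute constant and $T=8(2S+1)\ln M$, then
\[
\sum_{j=1}^J2^{j/2}N_j^S\,|x_j(T)|\le C_S/M .
\]
\end{lem}

\textit{Proof.} The $x_j$ are nonnegative and $\sum x_j^2=1$. The tails $E_j=\sum_{i\ge j}x_i^2$ are nonincreasing, since $\dot E_j=-2g_{j-1}x_{j-1}x_j^2$. For $2\le j\le J+1$ set
\[
t_j=\frac1{4g_{j-2}},\qquad\beta_j=4\sum_{i=j}^J\exp\Big(-\frac{g_{i-1}}{4g_{i-2}}\Big).
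\]
We have $g_{i-1}/g_{i-2}\ge N_i^{1/4}/\sqrt2$. So $\beta_j\le8\exp(-N_j^{1/4}/6)\le1/16$ for $j\le J$, and $\beta_{J+1}=0$.

We claim that $E_j(t)\le\beta_j$ for $t\ge t_j$. This is trivial for $j=J+1$. Assume it for $j+1$. The head $F=\sum_{i\le j-2}x_i^2$ obeys $\dot F\le2g_{j-2}\sqrt F$ and $F(0)=0$. Thus $F\le1/16$ on $[0,t_j]$. At any time in $[t_{j+1},t_j]$ at which $x_{j-1}\le1/2$, we get $x_j^2\ge5/8$, and so
\[
\dot x_{j-1}\ge\tfrac58g_{j-1}-\tfrac18g_{j-2}\ge\tfrac12g_{j-1}.
\]
Therefore $x_{j-1}\ge1/2$ on $[5/(4g_{j-1}),t_j]$. On this interval $\dot E_j\le-g_{j-1}(E_j-\beta_{j+1})$, whence
\[
E_j(t)\le\beta_{j+1}+4e^{-g_{j-1}t}.
\]
At $t=t_j$ the right side is $\beta_j$, which proves the claim.

For $j=1$ the same argument applies with $F=0$ and no upper limit on $t$. It gives $E_1(T)\le\beta_2+4e^{-T/4}$. Now $T\ge t_2=1$, $x_j\le\sqrt{E_j}$ and $N_1^Se^{-T/8}\le1/M$. Summing the bounds proves the lemma.\eop

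\textit{Proof of Theorem \ref{burst}.} For $0\le t\le T$ put $y(t)=x(T-t)$. For $T\le t\le2T$ put $y_J(t)=x_J(t-T)$, and $y_j(t)=-x_j(t-T)$ if $j<J$. This is a solution of (\ref{obukhov}). Solve (\ref{treeode}) with $y_v(0)=y_{|v|}(0)$. As $\eta\to0$, $y_v-y_{|v|}\to0$ uniformly on $[0,2T]$.

For small $\eta$, Lemmas \ref{tree} and \ref{back} thus give a resonant orbit such that, for $s\le S$,
\[
[\curl^sU]^2=1+O_S(1/M)\ \text{ at }t=0,\,2T,\qquad
[\curl^sU]^2=\rho^{2s}\big(1+O_S(1/M)\big)\ \text{ at }t=T.
\]
Since $\sum_{|v|=j}\sqrt{\pi_v}\le2^{j/2}$, we also have $\sum_v|k_v||a_v(0)|\le1+O_S(1/M)$. Take $\rho_0=M=C_S/\epsilon$ with $C_S$ large, and apply Theorem \ref{shadow} with a sufficiently small error.\eop

%-------------------------------------------------
\section{Coupled resonant Euler systems: the case of a general hydrodynamic system}
%-------------------------------------------------

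\begin{thm}\label{universal} (Universality.)
Let $\kappa_i>0$ and $|\zeta_i|\le\kappa_i$ for $1\le i\le n$, and let $B$ satisfy (\ref{hydro}). For all $T>0$, $S\ge1$ and $\epsilon>0$ there is $\delta>0$ with the following property. Take any cylinder and any $D$. In the fast rotation regime there are smooth fields $W_1(t),\dots,W_n(t)$ such that, for all $t$ and $0\le s\le S$,
\begin{equation}\label{gram}
\begin{aligned}
\big|\mu^{-2s}\langle\curl^sW_i,\curl^sW_j\rangle-\kappa_i^{2s}\delta_{ij}\big|&\le\epsilon,\\
\big|\mu^{-1}\langle W_i,\curl W_j\rangle-\zeta_i\delta_{ij}\big|&\le\epsilon .
\end{aligned}
\end{equation}
For \emph{every} solution $y$ of (\ref{hydro}) with $|y(0)|\le2$, there is a smooth solution $u$ of (\ref{EC}) on $[0,T/(\delta\mu)]$ which satisfies, on this interval,
\begin{equation}\label{follow}
\Big\|u(t)-\sum_iy_i(\delta\mu t)\,W_i(t)\Big\|_{S,\mu}\le\epsilon,
\end{equation}
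\begin{equation}\label{norms}
\Big|\mu^{-2s}\,\Xi_s(t)-\sum_i\kappa_i^{2s}y_i(\delta\mu t)^2\Big|\le\epsilon,\qquad0\le s\le S .
\end{equation}
The datum $u(0)\in C_c^\infty(D)$ is an affine function of $y(0)$. Each $W_i$ is a finite sum of plane waves multiplied by a cutoff, and does not depend on $y$.
\end{thm}

\begin{rem}\label{converse}
The conservation laws in (\ref{hydro}) are necessary. Suppose that (\ref{gram}) and (\ref{follow}) hold for some $T>0$ and all $\epsilon$. The energy and the helicity of $u$ are constant. Letting $\epsilon\to0$, we find that $\sum y_i^2$ and $\sum\zeta_iy_i^2$ are constant along every orbit starting in the ball.

The choice $\zeta=0$ covers every energy-conserving quadratic system. The choice $\zeta_i=\pm\kappa_i$ makes each $W_i$ an approximate Beltrami field. It covers the single and coupled rigid bodies of {\em\cite{G-M-N}}, with arbitrary eigenvalues and coupling constants.
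\end{rem}

\begin{cor}\label{shape} (Bursts of prescribed shape.)
Let $\kappa_1,\dots,\kappa_n>0$, and let $E_1,\dots,E_n\ge0$ be continuous functions on $[0,1]$ with sum $1$. For all $S$ and $\epsilon$ there is $\delta>0$ such that in every cylinder, in the fast rotation regime, some smooth solution of (\ref{EC}) satisfies
\[
\Big|\mu^{-2s}\,\Xi_s\Big(\frac t{\delta\mu}\Big)-\sum_i\kappa_i^{2s}E_i(t)\Big|\le\epsilon,\qquad0\le t\le1,\quad0\le s\le S .
\]
In particular, the rescaled enstrophy approximates any given positive continuous function on $[0,1]$.
\end{cor}

\textit{Proof.} Approximate $(\sqrt{E_i})_i$ uniformly by a smooth curve $z(t)$ on the unit sphere. Then $\dot z=Az$, where $A=\dot zz^T-z\dot z^T$ is skew. Approximate $A$ uniformly on $[0,1]$ by a finite sum $\sum_{m\ge0}A_m\cos mt$ with skew coefficients. Consider the following system, made of rotor gates in the sense of \cite{Ta1}:
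\[
\dot y=\frac1\eta\sum_mp_mA_my,\qquad\dot p_m=-\frac m\eta\,c\,q_m,\qquad\dot q_m=\frac m\eta\,c\,p_m,\qquad\dot c=0 .
\]
It conserves energy. It has a solution with $c=\eta$, $p_m=\eta\cos mt$, $q_m=\eta\sin mt$, and $y$ close to $z$ and independent of $\eta$. Give the new variables wave number $1$, take $\eta$ small, and apply Theorem \ref{universal} with $\zeta=0$. For the last assertion take $n=2$, with $\kappa_1^2$ below and $\kappa_2^2$ above the range of the function.\eop

We have no useful lower bound for $\delta$, so the corollary does not contain Theorem \ref{burst}. The proof of Theorem \ref{universal} consists of three reductions.

\subsection{Reduction to coupled $SO(3)$ rigid bodies}

Let $K=2\max\kappa_i$, and let $\ell,\beta>0$ be small. Over each index $i$ we place \textit{nodes} $\alpha$, each with an eigenvalue $\la_\alpha$ and a weight $c_\alpha$:
\begin{itemize}
\item two \textit{principal} nodes, with $\la_\alpha=\pm\kappa_i$ and $c_\alpha=\big(\frac12(1\pm\zeta_i/\kappa_i)\big)^{1/2}$;
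\item two \textit{auxiliary} nodes, with $\la_\alpha=K\pm4^i\ell$ and $c_\alpha=\beta$.
\end{itemize}
A node of weight zero is deleted. Let $i(\alpha)$ be the index under $\alpha$. Then
\begin{equation}\label{weights}
\sum_{i(\alpha)=i}c_\alpha^2=1+2\beta^2,\qquad\sum_{i(\alpha)=i}\la_\alpha c_\alpha^2=\zeta_i+2K\beta^2 .
\end{equation}

A \textit{body} $g$ is a set of three distinct nodes, at most one of which is principal. We fix $\ell$ so small that the eigenvalues $\la_1,\la_2,\la_3$ of every body are distinct, that their moduli are at most $2K$ and satisfy the strict triangle inequalities, and that in any ordering
\begin{equation}\label{disc}
(\la_1+\la_2-2\la_3)^2(2\la_1^2+2\la_2^2-\la_3^2)\ne\big(2\la_1\la_2-\la_3(\la_1+\la_2)\big)^2 .
\end{equation}
The last condition is verified in the Appendix.

Order each body as $(\alpha_1,\alpha_2,\alpha_3)$. Let $d^g$ be the vector with entries $\la_2-\la_3$, $\la_3-\la_1$, $\la_1-\la_2$ at these nodes, and $0$ elsewhere. Given real constants $\Gamma_g$, the coupled rigid body system is
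\begin{equation}\label{bodies}
\dot z_\alpha=\sum_{g=\{\alpha,\alpha',\alpha''\}}\Gamma_g\,d^g_\alpha\,z_{\alpha'}z_{\alpha''}.
\end{equation}

\begin{lem}\label{reduce}
There are constants $\Gamma_g$ such that $z_\alpha=c_\alpha y_{i(\alpha)}$ solves (\ref{bodies}) whenever $y$ solves (\ref{hydro}).
\end{lem}

\textit{Proof.} Let $\mathfrak m$ be a cubic monomial in $y$, and let $b_i$ be its coefficient in $y_iB_i(y)$. Then $b_i=0$ unless $y_i$ divides $\mathfrak m$, and $\sum b_i=\sum\zeta_ib_i=0$. In particular $b=0$ if $\mathfrak m$ is a cube. So assume that it is not.

Let $I$ be the set of nodes over the indices which occur in $\mathfrak m$. Say that a body lies over $\mathfrak m$ if $\prod_{\alpha\in g}y_{i(\alpha)}=\mathfrak m$. We claim that the vectors $d^g$ of these bodies span the orthogonal complement of $(1)_{\alpha\in I}$ and $(\la_\alpha)_{\alpha\in I}$ in $\bR^I$.

Suppose that $f$ is orthogonal to all these $d^g$. Then the three points $(\la_\alpha,f_\alpha)$ of each body lie on a nonvertical line. Two bodies with two common nodes have the same line. Any two purely auxiliary bodies over $\mathfrak m$ are joined by a chain of such steps. Every principal node of $I$ forms a body over $\mathfrak m$ with two auxiliary nodes. Hence all the points lie on one line, and $f$ is an affine function of $\la$. This proves the claim.

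By (\ref{weights}), the vector $(c_\alpha^2b_{i(\alpha)})_{\alpha\in I}$ lies in that complement. Write it as
\[
c_\alpha^2\,b_{i(\alpha)}=\sum_{g\text{ over }\mathfrak m}\Gamma_g\Big(\prod_{\alpha'\in g}c_{\alpha'}\Big)d^g_\alpha .
\]
Each body lies over exactly one monomial, so this defines the $\Gamma_g$; we put $\Gamma_g=0$ over cubes. Multiply by $\mathfrak m$ and sum over $\mathfrak m$. We find that $z_\alpha$ times the right side of (\ref{bodies}) equals $c_\alpha^2y_{i}B_{i}(y)$, where $i=i(\alpha)$. Divide this polynomial identity by $c_\alpha y_i$.\eop

\subsection{Resonant frequencies}

To become a triad, a body needs frequencies proportional to the numbers $|d^g_\alpha|$. Bodies which share nodes will in general make conflicting demands. We resolve this by giving each node many frequencies, which form a F{\o}lner set.

The three nonzero entries of $d^g$ have sum zero. Relabel the nodes of $g$ as $0,1,2$, so that the entry at $0$ has the sign opposite to the other two. Let $m_0,m_1,m_2$ be the moduli of the entries. Then
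\[
m_0=m_1+m_2,\qquad\la_0m_0=\la_1m_1+\la_2m_2 .
\]
Fix $\sigma_*\in(0,1)$ so small that the numbers $|\la_a|(1-\sigma_a^2)^{1/2}$ of every body satisfy the strict triangle inequalities whenever all $\sigma_a\in(0,\sigma_*)$.

Let $\Sigma\subset(0,\sigma_*)$ be finite. A \textit{site} is a pair $v=(\alpha,\sigma)$ with $\sigma\in\Sigma$. We write $\la_v=\la_\alpha$ and $\sigma_v=\sigma$. For each body, and each $r>0$ such that $rm_0,rm_1,rm_2\in\Sigma$, place a \textit{copy} of the body on the three sites with these frequencies. Let $\dot Z=Q(Z)$ be the system (\ref{bodies}) formed with these copies.

\begin{lem}\label{folner}
Given $\epsilon'>0$, one can choose $\Sigma$ with the following property. Let $z$ be as in Lemma \ref{reduce}, with $|y(0)|\le2$, and let $Z_{(\alpha,\sigma)}(0)=z_\alpha(0)$. Then
\[
\frac1{|\Sigma|}\sum_{\alpha,\sigma}|Z_{(\alpha,\sigma)}(t)-z_\alpha(t)|^2\le\epsilon',\qquad0\le t\le T .
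\]
\end{lem}

\textit{Proof.} Call $\sigma\in\Sigma$ interior if $\sigma m_a/m_b\in\Sigma$ for every body and all $a,b$. Let $N$ be the number of points of $\Sigma$ which are not interior. A site over $\alpha$ lies in at most one copy of each body containing $\alpha$, and in exactly one if its frequency is interior.

Put $\tilde Z_{(\alpha,\sigma)}=z_\alpha$. Then $\frac d{dt}\tilde Z-Q(\tilde Z)$ has Euclidean norm at most $C\sqrt N$, with $C$ independent of $\Sigma$. The matrix $DQ(\tilde Z)$ has bounded entries, and boundedly many nonzero entries in each row and column. So its norm is bounded independently of $\Sigma$. Each copy conserves energy, so $w\cdot Q(w)=0$ for all $w$. Hence $w=Z-\tilde Z$ obeys
\[
\tfrac d{dt}|w|^2\le C(|w|^2+N),
\]
and $|w|^2\le C_TN$ on $[0,T]$.

The ratios $m_a/m_b$ generate a multiplicative group of positive reals which is isomorphic to some $\mathbf Z^p$. Take for $\Sigma$ a large cube in this group, multiplied by a constant which brings it into $(0,\sigma_*)$. Then $N/|\Sigma|$ is as small as we like.\eop

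Set $X=|\Sigma|^{-1/2}Z$. From now on $g$ denotes a copy. Its contribution to the equation for $X$ has the form (\ref{triad}), with a real constant $\hat\Gamma_g$ in place of $\gamma$. We write this system as $\dot X=\hat Q(X)$. Formula (\ref{triad}) defines $\hat Q$ for complex $X$ as well.

\subsection{Catalytic coupling of independent triads}

For each copy $g$, choose a triad of waves with the eigenvalues and frequencies of its three sites. This is possible because the vertical components $\la_v\sigma_v$ add up correctly, and the horizontal lengths form a nondegenerate triangle. By (\ref{gamma}), its coefficient $\gamma_g$ is positive. At each site $v$, add two \textit{idle} waves with eigenvalue $\la_v$ and frequency $\sigma_v$.

A \textit{block} is one of these triads, or one idle wave. Different blocks have no wave in common, and each block may be rotated freely about $\ez$. Let $a_v$ be the vector of the amplitudes of all waves at the site $v$. Let $\mathcal N(a)$ be the sum of the triad terms (\ref{triad}).

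We couple the waves at each site through the two-wave, or catalytic, resonances of \cite{B-M-N}. The next lemma is proved in the Appendix.

\begin{lem}\label{catalyst}
The blocks can be rotated so that the vectors $\pm k_j$ are distinct and the following holds. Let $A_v$ be real symmetric matrices with zero diagonal. There is a real trigonometric polynomial $U_c=w(x_1,x_2)\,\ez$ with zero mean, depending linearly on $(A_v)$, such that
\[
U=U_c+\Big(\sum_ja_j(t)\Phi_je^{i(k_j\cdot x+\sigma_j\tau)}+c.c.\Big)
\]
is a resonant orbit whenever
\begin{equation}\label{coupled}
\dot a_v=-iA_va_v+\mathcal N_v(a)\qquad\text{for all sites }v .
\end{equation}
\end{lem}

We choose $A_v$ so as to hold $a_v$ near a prescribed complex line. The argument is that of a strong constraining force \cite{Ru-Un}.

\begin{lem}\label{lock}
Fix $\eta>0$. For small $\theta>0$ there are real unit vectors $\psi_v$, and matrices $A_v$ as above with entries at most $\eta$ in modulus, with the following property. Let $X$ solve $\dot X=\hat Q(X)$ with real data. Then the solution of (\ref{coupled}) with $a_v(0)=X_v(0)\psi_v$ satisfies
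\[
a_v(t)=e^{i\eta\sigma_vt}X_v(\theta^3t)\,\psi_v+O(\theta^{1/2}),\qquad0\le t\le T\theta^{-3}.
\]
The error is uniform for $X(0)$ in a bounded set; its constant may depend on $\eta$.
\end{lem}

\textit{Proof.} Let $p_g$ be the real cube root of $\hat\Gamma_g/\gamma_g$. At the site $v$, let $f$ be the real unit vector with entry $\theta p_g/\sqrt2$ at the wave of each triad $g$, and with equal positive entries at the two idle waves. Put
\[
\Lambda=\operatorname{diag}\Big(\sqrt{1-f_j^2}\Big),\qquad G_v=\Lambda^{-1}(I-ff^T)\Lambda^{-1},\qquad\psi_v=\frac{\Lambda f}{|\Lambda f|}.
\]
The matrix $G_v$ is symmetric and nonnegative, it has unit diagonal, and $G_v\psi_v=0$. Since $\Lambda\le I$,
\begin{equation}\label{gap}
\bar b\cdot G_vb=\min_{z\in\mathbf C}|\Lambda^{-1}(b-z\Lambda f)|^2\ge\operatorname{dist}(b,\mathbf C\psi_v)^2 .
\end{equation}
Also $|\Lambda f|^2=1-\sum f_j^4=\frac12+O(\theta^2)$. So the entry of $\psi_v$ at the wave of the triad $g$ is $\theta p_g+O(\theta^3)$.

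Take $A_v=\eta\sigma_v(G_v-I)$, and write $a_v=e^{i\eta\sigma_vt}b_v$. This substitution preserves the triad terms, because $\sigma_0=\sigma_1+\sigma_2$. Equation (\ref{coupled}) becomes
\[
\dot b_j=-i\sigma_j\frac{\partial H}{\partial\bar b_j},\qquad
H=\eta\sum_v\bar b_v\cdot G_vb_v+2\sum_g\gamma_g\operatorname{Im}(\bar b_{g,0}\,b_{g,1}\,b_{g,2}).
\]
Both $H$ and $|b|^2$ are conserved. Our data are real and lie in the kernels of the $G_v$, so $H=0$.

Decompose $b_v=Y_v\psi_v+r_v$ with $r_v\perp\psi_v$. Every wave of a triad has amplitude at most $C\theta+|r|$. From $H=0$ and (\ref{gap}) we get
\[
\eta\,|r|^2\le C(\theta+|r|)^3 .
\]
As long as $|r|\le\theta$, this gives $|r|\le C_\eta\theta^{3/2}$. Since $r(0)=0$, the latter bound holds for all time if $\theta$ is small.

Finally $\dot Y_v=\psi_v\cdot\mathcal N_v(b)$. In this expression each triad appears with the factor $\gamma_g(\theta p_g)^3=\theta^3\hat\Gamma_g$. Therefore
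\[
\dot Y=\theta^3\hat Q(Y)+O(\theta^{7/2}).
\]
Gronwall's inequality in the variable $\theta^3t$ completes the proof.\eop

\textit{Proof of Theorem \ref{universal}.} Let $\delta=\theta^3$, and define
\[
F_i(\tau,x)=|\Sigma|^{-1/2}\sum_{v=(\alpha,\sigma)}c_\alpha\sum_{j\text{ at }v}\psi_{v,j}\,\Phi_je^{i(k_j\cdot x+\sigma\tau)}+c.c.,
\]
where $\alpha$ runs over the principal nodes over $i$, and $\sigma$ over $\Sigma$. The wave vectors are distinct, so
\[
[\curl^sF_i,\curl^sF_j]=\kappa_i^{2s}\delta_{ij},\qquad[F_i,\curl F_j]=\zeta_i\delta_{ij}.
\]
Lemmas \ref{reduce}--\ref{lock} associate with each solution $y$ a resonant orbit $U$, whose initial value is affine in $y(0)$. For $|y(0)|\le2$ and $t\le T/\delta$, consider
\[
U(t,\tau,\cdot)-\sum_iy_i(\delta t)\,F_i(\tau+\eta t,\cdot).
\]
This difference is a sum of four errors. We make them small in the norm $[\,\cdot\,]$ in the following order.
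\begin{itemize}
\item[1.] The auxiliary nodes contribute $O(\beta)$. Choose $\beta$; this fixes the $\Gamma_g$.
\item[2.] Lemma \ref{folner} contributes at most $\sqrt{\epsilon'}$. Choose $\Sigma$, and then the rotations of the blocks.
\item[3.] The field $U_c$ contributes $O(\eta)$, uniformly in $\theta$. Choose $\eta$.
\item[4.] Lemma \ref{lock} contributes $O(\theta^{1/2})$. Choose $\theta$.
\end{itemize}
All wave vectors, including those of $U_c$, have length at most $4K$. So the first $S$ curls of the difference are small too. Apply Theorem \ref{shadow} to this family of orbits on $[0,T/\delta]$, and put
\[
W_i(t)=\mathcal TF_i\big((\Omega+\eta\mu)t,\cdot\big).
\]
Parts (i) and (iii) of that theorem give (\ref{gram}) and (\ref{follow}). These two estimates, used with a smaller $\epsilon$, imply (\ref{norms}).\eop

\section*{\small APPENDIX}

\textit{Verification of (\ref{disc}).} Let $\mathcal D$ be the left side minus the right side. It is symmetric in $\la_1,\la_2$. Suppose first that the body has a principal node, with eigenvalue $\la$, so that $0<|\la|\le K/2$. As $\ell\to0$,
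\[
\mathcal D\to2\la^2(K-\la)^2\ \text{ if }\la_1=\la,\qquad
\mathcal D\to4(K-\la)^2(3K^2-\la^2)\ \text{ if }\la_3=\la .
\]
Both limits are positive. If all three nodes are auxiliary, then $\la_a=K+n_a\ell$ with distinct $n_a\in\{\pm4^i\}$, and
\[
\mathcal D=2K^2(n_1+n_2-2n_3)^2\ell^2+O(\ell^3).
\]
The sum $n_1+n_2$ is zero or has even $2$-adic valuation, whereas $2n_3$ has odd valuation. So $\mathcal D\ne0$ for small $\ell$.

\medskip

\textit{Proof of Lemma \ref{catalyst}.} Rotate each block, together with its vectors $\Phi_j$, through its own angle. This does not change the $\gamma_g$. We impose finitely many conditions. Each says that some trigonometric polynomial in the angles does not vanish. It suffices to check that none of these polynomials vanishes identically.

Let $q_j\ne0$ be the horizontal part of $k_j$. Within a triad no two of the $q_j$ are parallel. Hence the vectors $\pm k_j$ are distinct for generic angles.

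\textit{Two waves or conjugates from different blocks.} The length $|k_1+k_2|$ is a nonconstant function of the angles, and the other quantities in (\ref{NR}) are constant. So (\ref{NR}) can fail identically only if $\sigma_1+\sigma_2=0$ and $\la_1\sigma_1+\la_2\sigma_2=0$. Then $\la_1=\la_2$, and the pair is inactive anyway.

\textit{Two waves or conjugates from the same triad.} Replace the wave $0$ by its conjugate, and number the three waves in any order. Then $k_1+k_2+k_3=0$, and the frequencies are proportional to $\la_2-\la_3$, $\la_3-\la_1$, $\la_1-\la_2$. Apart from the pairs of the triad and pairs with equal eigenvalues, we need only consider pairs of the form $(1,\bar2)$. Since $|k_1-k_2|^2=2\la_1^2+2\la_2^2-\la_3^2$, condition (\ref{NR}) for such a pair is exactly (\ref{disc}).

\textit{A wave and the vertical flow.} For distinct waves $l,m$ at the same site, put $p_{lm}=k_l-k_m=q_l-q_m$. Note that $l$ and $m$ lie in different blocks. We take
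\[
U_c=\sum_{(l,m)}w_{lm}\,e^{ip_{lm}\cdot x}\,\ez,\qquad w_{ml}=\bar w_{lm}.
\]
This is a sum of waves of frequency zero, and $U_c\cdot\nabla U_c=0$. The interaction of a wave $j$ with the term $(l,m)$ satisfies (\ref{NR}) unless $|k_j+p_{lm}|=|k_j|$, that is,
\[
q_j\cdot q_l-q_j\cdot q_m-q_l\cdot q_m+|q_l|^2=0 .
\]
This holds for $j=m$. It holds identically for no other $j$, as the following cases show.
\begin{itemize}
\item If $j$ is in neither block, the mean of the left side over the angles is $|q_l|^2>0$.
\item If $j$ is in the block of $l$, the part which depends on the angle of $m$ is $-(q_j+q_l)\cdot q_m$, and $q_j+q_l\ne0$.
\item If $j\ne m$ is in the block of $m$, the part which depends on the angle of $l$ is $(q_j-q_m)\cdot q_l$, and $q_j\ne q_m$.
\end{itemize}
The case of conjugate waves follows by conjugation. So for generic angles the term $(l,m)$ only transfers the wave $m$ to the wave $l$, and $\bar l$ to $\bar m$. In particular the $p_{lm}$ are distinct and nonzero.

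It remains to compute the coupling. The term $(l,m)$ contributes $-i\,w_{lm}M_{lm}a_m$ to $\dot a_l$, where
\[
M_{lm}=(k_m\cdot\ez)(\bar\Phi_l\cdot\Phi_m)+(\Phi_m\cdot p_{lm})(\bar\Phi_l\cdot\ez).
\]
At angles for which $k_l=k_m$, we have $|M_{lm}|=|k_m\cdot\ez|\ne0$. So $M_{lm}\ne0$ for generic angles.

On fields $F$ with $\curl F=\la_vF$, the interaction with $U_c$ in Lam\'e form is $F\mapsto F\times(\curl U_c-\la_vU_c)$. This map is skew, so $M_{ml}=\bar M_{lm}$. We may therefore take $w_{lm}=(A_v)_{lm}/M_{lm}$.

We have now accounted for all resonant terms. They are the triad terms and the linear terms of (\ref{coupled}). None of them acts on $U_c$ or creates a new wave.\eop

\end{document}
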